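\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title{Non-uniqueness and Failure of the Inviscid Limit for Energy Conserving Solutions of the Incompressible Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a compactly supported stationary solution $\bar u$ of the two-dimensional Euler equations, with no external force, which is also the initial value of a non-stationary solution. Both solutions have vorticity in $L^p$ for every $p<\infty$, belong to $C^{0,\alpha}$ for every $\alpha<1$, and conserve energy. The Navier--Stokes solutions with the fixed initial value $\bar u$ converge to the first one along one sequence of vanishing viscosities, and to the second one along another. The regularity of $\bar u$ is optimal on the scale of Yudovich's uniqueness condition for $\|\nabla\bar u\|_{L^p}$.
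\end{abstract}

\tableofcontents

\section{Introduction and preliminary results}

This paper establishes the following result.

\begin{theorem}\label{main}
Let $\Omega$ be $\R^2$, $\T^2$, or a smooth bounded simply connected planar domain. Let $h:[1,\infty)\to[1,\infty)$ be nondecreasing, with
\begin{equation}\label{osgood}
\int_1^\infty\frac{dp}{p\,h(p)}<\infty .
\end{equation}
Then the Euler equations
\begin{equation}\label{euler}
\partial_tu+u\cdot\nabla u+\nabla\Pi=0,\quad \nabla\cdot u=0\quad\hbox{in }\Omega,\qquad u\cdot\vec n=0\quad\hbox{on }\partial\Omega,
\end{equation}
have a stationary solution $\bar u$, compactly supported in $\Omega$ and smooth away from one point, which satisfies
\begin{equation}\label{regularity}
\|\nabla\bar u\|_{L^p}\le C\,p\,h(p)\qquad\hbox{for }1\le p<\infty
\end{equation}
and has the following two properties.

{\rm(i)} There is a global weak solution $u$ of \eqref{euler}, with $u(0)=\bar u$, which is not stationary on any interval $[0,T]$. For all $2\le p<\infty$ and $t\ge0$,
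\[
u\in L^\infty((0,\infty);W^{1,p}(\Omega)),\quad \|u(t)\|_{L^2}=\|\bar u\|_{L^2},\quad \|\curl u(t)\|_{L^p}=\|\curl\bar u\|_{L^p}.
\]

{\rm(ii)} Let $u^\nu$ be the solution of the Navier--Stokes equations
\begin{equation}\label{ns}
\partial_tu^\nu+u^\nu\cdot\nabla u^\nu+\nabla\Pi^\nu=\nu\Delta u^\nu,\qquad\nabla\cdot u^\nu=0,\qquad u^\nu(0)=\bar u,
\end{equation}
with $u^\nu\cdot\vec n=\curl u^\nu=0$ on $\partial\Omega$ if there is a boundary. There are sequences $\nu_k\to0$ and $\nu_k'\to0$ such that $u^{\nu_k}\to u$ and $u^{\nu_k'}\to\bar u$, uniformly on compact subsets of $\overline\Omega\times[0,\infty)$.

If only {\rm(i)} is required, $\bar u$ can be taken to be a circular flow.
\end{theorem}

At this regularity \eqref{euler} holds almost everywhere. Problem \eqref{ns} has a unique global strong solution, which depends continuously on the initial value in $L^2$; see \cite{Lions,Bardos} for the boundary condition. An admissible choice of $h$ is $h(p)=(1+\log p)^2$.

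The solutions in the theorem belong to $L^\infty((0,\infty);C^{0,\alpha}(\overline\Omega))$ for every $\alpha<1$. They therefore lie well inside the class $L^3_tC^{0,\alpha}_x$, $\alpha>\frac13$, in which the energy is conserved, as predicted by Onsager and proved by Constantin, E and Titi \cite{CET} and, in bounded domains, by Bardos and Titi \cite{BT}. For $\alpha<\frac13$ both conservation and uniqueness fail \cite{Isett,GR}. This leaves the question whether conservative solutions are determined by their initial values or, failing that, by the vanishing viscosity limit. The theorem answers both in the negative.

In terms of the vorticity, the first question goes back to Yudovich, who proved uniqueness when the vorticity is bounded or very mildly unbounded \cite{Y63,Y95}. Solutions with vorticity in $L^p$ exist for every $p>1$ \cite{DM}. Vishik \cite{Vishik} showed that for $2<p<\infty$ they need not be unique if a suitable singular force is added; see also \cite{ABC,CFMS}, and \cite{BHP} for forced three-dimensional flows above Onsager's exponent. Without a force, Bressan and Murray \cite{BM} gave numerical evidence of non-uniqueness, and Bru\`e, Colombo and Kumar \cite{BCK} proved it by convex integration for $p$ slightly larger than $1$. See \cite{CZZ} for recent work on the sharpness of weak--strong uniqueness. To our knowledge, no unforced example was known with $p\ge2$, or with $u\in L^\infty_tC^{0,\alpha}_x$ and $\alpha>\frac13$.

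As for the second question, viscosity does select a single solution for shear flows \cite{BTW}. Lack of selection is known for passive scalars \cite{CCS} and for the Navier--Stokes equations with forces depending on the viscosity \cite{BCCDS}. The inviscid limit in Vishik's forced setting is studied in \cite{ACM}. In \eqref{ns} there is no force, and only the viscosity varies.

Our mechanism is the inverse cascade of errors proposed by Lorenz \cite{Lorenz}, now often discussed under the name of spontaneous stochasticity \cite{TBM}. Transfers from small to large scales along a lacunary sequence have been used to prove non-uniqueness for a dyadic model \cite{Palasek} and for the Navier--Stokes equations with critical data \cite{CP}. Here $\bar u$ consists mainly of concentric unstable rings, the smaller ones turning faster. When a ring breaks up, its Reynolds stress excites the unstable mode of the next larger ring, and by \eqref{osgood} infinitely many such steps take a finite time. The difficulty is to bound the excitation from below, since almost nothing is known about a ring after it has broken up. We show that all the rings break up in asymptotically the same way. The excitation is then a value of one nonzero holomorphic function, and we choose the ratio of consecutive time scales so as to avoid its zeros.

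The proof is divided into a series of propositions. We begin with the linear ones.

\medskip
We assume that $0\in\Omega$, and write $D_R=\{|x|<R\}$, $x^\perp=(-x_2,x_1)$, $\bar z=x_1-ix_2$, $\|\cdot\|_p=\|\cdot\|_{L^p}$ and $\|\cdot\|=\|\cdot\|_2$. Let $H$ be the space of square integrable divergence free fields, tangent to the boundary, and of mean zero in the case of the torus. We denote by $\PP$ the orthogonal projection on $H$, and by $\la\cdot,\cdot\ra$ the \emph{bilinear} $L^2$ pairing. A field $w\in H$ is determined by $\zeta=\curl w$, and
\begin{equation}\label{BS}
\|w\|_4\le C\|\zeta\|_{4/3},\qquad \|w\|_\infty^2\le C\|\zeta\|_{4/3}\|\zeta\|_4,\qquad\|\nabla w\|_p\le C_p\|\zeta\|_p
\end{equation}
for $1<p<\infty$. The constants do not change when the domain is dilated. We set
\[
N(w)=\|w\|+\|\curl w\|_{4/3}+\|\curl w\|_4,\qquad \gamma=\tfrac1{100},\qquad\kappa=\tfrac1{20}.
\]

A \emph{vortex} is a smooth compactly supported field of the form $\varpi(|x-x_0|)(x-x_0)^\perp$. A finite sum $\bar U$ of vortices with disjoint supports is a stationary solution of \eqref{euler}. Let $\bar\omega=\curl\bar U$, and let $Lw=-\PP(\bar U\cdot\nabla w+w\cdot\nabla\bar U)$ be the linearized operator on $H$. The equation $\partial_tw=Lw$ reads
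\begin{equation}\label{linear}
\partial_t\zeta+\bar U\cdot\nabla\zeta+w\cdot\nabla\bar\omega=0 .
\end{equation}
We shall use three elementary facts.

(F1) The flow $X_t$ of $\bar U$ rotates circles. Hence $\nabla X_t$ grows at most linearly in $t$, and the higher derivatives at most polynomially. Since $\|w\|$ is the norm of $\zeta$ in the dual of $\dot H^1_0$, the transport part of \eqref{linear} generates a group on $H$ of norm at most $C(1+|t|\,\|\nabla\bar U\|_\infty)$. The last term of \eqref{linear} defines a bounded operator on $H$. More precisely, the part of it which comes from any subfamily of the vortices, with vorticity profiles $g_i(r)$, has norm at most $\max_i\sup_r r|g_i'(r)|$. This follows from the Poincar\'e inequality on circles, because $w$ has zero flux through each circle.

(F2) A field $\Phi=\nabla^\perp\varphi\in H$ satisfies the transposed eigenvalue equation $L^t\Phi=\lambda\Phi$ if and only if
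\begin{equation}\label{transposed}
\lambda\varphi-\bar U\cdot\nabla\varphi=\varphi_1,\qquad\hbox{where}\quad\nabla^\perp\varphi_1=-\PP(\bar\omega\nabla\varphi).
\end{equation}
In particular $\Delta\varphi_1=-\nabla^\perp\bar\omega\cdot\nabla\varphi$. Here stream functions vanish on the boundary, or are taken modulo constants if there is none.

(F3) Let $Z$ be a vortex which either has support disjoint from $\supp\bar U$, or is concentric with one of the vortices of $\bar U$ and supported in its support. Then $\bar U+sZ$ is stationary for every $s$, so $LZ=0$. Hence $\la Z,\Phi\ra=0$ whenever $L^t\Phi=\lambda\Phi$ with $\lambda\ne0$. For example, $\la\Delta\bar U,\Phi\ra=\la\Delta^2\bar U,\Phi\ra=0$.

\medskip
The basic ring is obtained by cutting a small hole in a classical unstable shielded vortex \cite{Flierl}. As in \cite{CFMS}, we start from a piecewise constant vorticity and then smooth it.

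\begin{proposition}\label{ring}
There is a vortex $V=\varpi(|x|)x^\perp$, supported in $D_2$ and vanishing near the origin, whose linearized operator $L_\infty$ on $H(\R^2)$ has the following properties. There are $\lambda\in\mathbb C$ with $\re\lambda=1$, and complex fields $\Xi,\Phi$, such that
\[
L_\infty\Xi=\lambda\Xi,\qquad L_\infty^t\Phi=\lambda\Phi,\qquad\la\Xi,\Phi\ra=1,\qquad\la\overline\Xi,\Phi\ra=0,
\]
and
\begin{equation}\label{dich0}
\|e^{tL_\infty}w\|\le Ce^{\gamma t/2}\|w\|\qquad\hbox{for $t\ge0$ and real $w$ with }\la w,\Phi\ra=0 .
\end{equation}
The function $\curl\Xi$ is smooth and supported in $\supp V$. Moreover,
\begin{equation}\label{nondeg}
\int\bar z^2\curl\Xi\,dx\neq0,\qquad\hbox{and}\qquad\Phi=c_0\nabla^\perp\bar z^2\ \hbox{ near }0,\ \hbox{ with }c_0\ne0 .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\beta\in C_c^\infty(-1,1)$ with $\beta\ge0$ and $\int\beta=1$. For small $\rho,\epsilon>0$ put
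\[
(J_1,J_2,J_3)=(2,-3,1),\qquad(\rho_1,\rho_2,\rho_3)=(\rho,1,\sqrt{3-2\rho^2}),\qquad r_a(y)=\rho_ae^{\epsilon y}.
\]
Define the smooth function $g(r)$ by $g(0)=0$ and $\int f\,dg=\sum_aJ_a\int f(r_a(y))\beta(y)\,dy$, and let
\[
\varpi(r)=\frac12\int_0^r\Big(1-\frac{s^2}{r^2}\Big)dg(s).
\]
Then $\curl V=g(|x|)$. Since $\sum J_a=\sum J_a\rho_a^2=0$, the field $V$ is supported in an annulus contained in $D_2$.

Let $X$ be the space of functions in $L^2(D_2)$ with mean zero. Define $\cC:H\to X$ by $\cC w=-w\cdot\nabla g$, and let $\cB f\in H$ be the field with vorticity $f\in X$. By the Poincar\'e inequality,
\begin{equation}\label{compact}
\|\cB f\|\le C\|f\|_{H^1(D_2)'},
\end{equation}
so $\cB$ is compact. By (F1), $L_\infty$ is the sum of the generator of a polynomially bounded group and the compact operator $\cB\cC$. Therefore, for each $c>0$, its spectrum in $\{\re z\ge c\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and $e^{tL_\infty}=O(e^{ct})$ on the complementary spectral subspace \cite[Proposition IV.2.12 and Theorem V.3.1]{EN}.

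We locate these eigenvalues in each angular mode $e^{im\theta}$. There are none for $m=0$, and by conjugation we may assume that $m\ge1$. By \eqref{linear}, the vorticity of a generalized eigenvector has the form $r^{-1}g'(r)f(r)e^{im\theta}$, with $f$ continuous. In terms of $f_a=f\circ r_a\in L^2(\beta\,dy)$, the operator $L_\infty$ acts on such fields as $-iA_m$, where
\[
(A_mf)_a(y)=m\varpi(r_a(y))f_a(y)+\frac12\sum_{b=1}^3J_b\int\min\Big(\frac{r_a(y)}{r_b(y')},\frac{r_b(y')}{r_a(y)}\Big)^mf_b(y')\beta(y')\,dy' .
\]
The diagonal blocks are self-adjoint, and the other blocks have norm at most $C(2/3)^m$. So the spectrum of $A_m$ lies within $C(2/3)^m$ of the real axis, uniformly for small $\rho,\epsilon$.

For fixed $m$, the operator $A_m$ converges in norm as $(\rho,\epsilon)\to0$. The limit acts on triples of mean zero functions by multiplication by $(0,m,0)$, and on triples of constants by the matrix
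\[
\begin{pmatrix}1&0&0\\0&m-\frac32&\frac12\,3^{-m/2}\\[2pt]0&-\frac32\,3^{-m/2}&\frac12\end{pmatrix}.
\]
The discriminant of the lower block is $(m-2)^2-3^{1-m}$. It is negative only for $m=2$, and then the eigenvalues of that block are $\frac12\pm\frac{i}{2\sqrt3}$. Consequently, for small $\rho,\epsilon$, the operator $L_\infty$ has a simple eigenvalue $\lambda$ close to $\frac1{2\sqrt3}-\frac i2$, in the mode $m=2$. Apart from $\lambda$ and $\bar\lambda$, the real parts of its unstable eigenvalues are as small as we wish. We fix such $\rho,\epsilon$ and multiply $V$ by a constant so that $\re\lambda=1$. This gives $\Xi$, $\Phi$ and \eqref{dich0}.

Finally, write $\Xi=\nabla^\perp(\psi(r)e^{2i\theta})$ and $\Phi=\nabla^\perp(\phi(r)e^{-2i\theta})$. By \eqref{linear} and \eqref{transposed}, both $\psi$ and $(\lambda+2i\varpi)\phi$ solve
\[
f''+\frac{f'}r-\frac{4f}{r^2}=\frac{2ig'}{r(\lambda+2i\varpi)}\,f .
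\]
They are thus smooth for $r>0$, and they cannot vanish on an interval. Hence $\phi=c_0r^2$ near $0$ and $\psi=c_1r^{-2}$ for $r>2$, with $c_0c_1\ne0$. Since $c_1=-\frac1{8\pi}\int\bar z^2\curl\Xi\,dx$, we obtain \eqref{nondeg}.
\end{proof}

Each ring will be surrounded by slower vortices, and possibly by a boundary. For $q>0$ and $R>2$, an \emph{$R$-environment} is a pair $(\Omega',B)$ of the following kind. The domain $\Omega'$ is a dilate of $\Omega$, by a factor at least $1$, which contains $D_R$. The field $B$ is a finite sum of vortices $\sigma\ell\,V((x-x_0)/\ell)$ with disjoint supports in $\Omega'\setminus D_R$, with sizes $\ell\ge1$, and with amplitudes $\sigma>0$ whose sum is at most $4q$.

Along a sequence of environments with $R\to\infty$, we write $w\rightharpoonup w_\infty$ if the fields $w\in H(\Omega')$ are bounded and converge weakly to $w_\infty\in H(\R^2)$ on every disc. We suppress the index of the sequence.

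\begin{lemma}\label{environment}
There are $q_0,R_0,C>0$ such that, for $q\le q_0$, $R\ge R_0$ and every $R$-environment, the linearized operator $L$ at $\bar U=V+B$ admits $\lambda'$ and $\Phi'$ with $L^t\Phi'=\lambda'\Phi'$ and the following properties.

{\rm(a)} $\|\Phi'\|_{H^4}\le C$, and $\curl\Phi'=0$ outside $\supp\bar U$.

{\rm(b)} Along any sequence with $R\to\infty$ one has $\lambda'\to\lambda$ and $\Phi'\to\Phi$ in $C^1_{\rm loc}$. Moreover $\la w,\Phi'\ra\to\la w_\infty,\Phi\ra$ whenever $w\rightharpoonup w_\infty$.

{\rm(c)} If $w$ is real, $\partial_sw=Lw+F$, and $a=\la w,\Phi'\ra$, then for $s\ge0$
\begin{equation}\label{duhamel}
\|w(s)\|\le C\Big(e^{\gamma s}\|w(0)\|+|a(s)|+\int_0^se^{\gamma(s-r)}\big(|a(r)|+\|F(r)\|\big)\,dr\Big).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to argue along an arbitrary sequence with $R\to\infty$. Define $\cB$ and $\cC$ as before, now on $\Omega'$; the bound \eqref{compact} is uniform. Write $L=L^0+\cB\cC$, and use the subscript $\infty$ for the case $(\Omega',B)=(\R^2,0)$. By (F1), $L^0$ differs from the transport operator by an operator of norm $O(q)$. For $q_0$ small this gives $\|e^{tL^0}\|\le Ce^{\gamma t/2}$ for $t\ge0$.

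Suppose that $w\rightharpoonup w_\infty$. Any limit point of $e^{tL}w$ is a finite energy distributional solution of \eqref{linear} in $\R^2$, with $\bar U=V$. Such solutions are unique, as one sees by testing with functions transported by $V$. Thus $e^{tL}w\rightharpoonup e^{tL_\infty}w_\infty$. The same holds for $L^0$, and hence for its resolvent in $\{\re z>\gamma\}$.

On that half plane consider the holomorphic family $\cK(z)=\cC(z-L^0)^{-1}\cB$ of operators on $X$. Let $f\in X$ converge weakly along the sequence, and set $v=(z-L^0)^{-1}\cB f$. Since
\[
(z+\bar U\cdot\nabla)\curl v=f-v\cdot\nabla\curl B,
\]
the functions $\curl v$ are bounded in $L^2$. So $v$ converges strongly in $L^2(D_2)$. It follows that $\cK(z)$ is compact and converges in norm to $\cK_\infty(z)$, locally uniformly in $z$.

Near $\lambda$, the operator $I-\cK_\infty(z)$ fails to be invertible precisely at $z=\lambda$. If $I-\cK(z)$ were invertible on a small closed disc about $\lambda$ along a subsequence, the maximum principle would bound its inverse at $\lambda$ uniformly, which is impossible. Hence there are $\lambda'\to\lambda$ and unit functionals $\Lambda$ on $X$ with $\Lambda\cK(\lambda')=\Lambda$. Define
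\[
\la w,\Phi'\ra=\Lambda\,\cC(\lambda'-L^0)^{-1}w .
\]
Then $L^t\Phi'=\lambda'\Phi'$ and $\la\cB f,\Phi'\ra=\Lambda f$. Since $\cK_\infty(\lambda)$ is compact, $\Lambda$ converges in norm along subsequences. The limit defines, by the same formula, a nonzero multiple of $\Phi$, because $\lambda$ is simple. We normalize $\Phi'$ by $\la w_0,\Phi'\ra=\la w_0,\Phi\ra$, where $w_0$ is a fixed test field for which the right side is not zero. The last assertion of (b) follows.

By \eqref{transposed}, $\Phi'=\nabla^\perp\varphi$ with $\varphi=\int_0^\infty e^{-\lambda't}\varphi_1\circ X_t\,dt$. Since all the sizes $\ell$ are at least $1$, (F1) and elliptic regularity give the uniform bounds
\[
\|\nabla\varphi\|_{H^{m+1}}\le C_m\|\nabla\varphi_1\|_{H^{m+1}}\le C_m\|\nabla\varphi\|_{H^m}.
\]
Outside $\supp\bar U$ one has $\lambda'\Delta\varphi=\Delta\varphi_1=0$. This proves (a), and the convergence in $C^1_{\rm loc}$.

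Next let $w$ be real, with $\|w\|=1$ and $\la w,\Phi'\ra=0$. Along a subsequence $w\rightharpoonup w_\infty$, and $\la w_\infty,\Phi\ra=0$ by (b). We have
\[
e^{TL}w=e^{TL^0}w+\int_0^Te^{(T-t)L^0}\cB\cC e^{tL}w\,dt .
\]
Here $\cC e^{tL}w$ converges to $\cC e^{tL_\infty}w_\infty$ weakly in $X$, hence strongly in $H^1(D_2)'$. By \eqref{compact} and \eqref{dich0},
\[
\limsup\|e^{TL}w\|\le C(1+T)e^{\gamma T/2}.
\]
Fix $T$ so that the right side is smaller than $e^{\gamma T}$. The real kernel of $\la\cdot,\Phi'\ra$ is invariant, so iteration gives $\|e^{tL}\|\le Ce^{\gamma t}$ on this kernel when $R$ is large.

Finally, $\la2\re(a\Xi),\Phi\ra=a$ for $a\in\mathbb C$. So there is a uniformly bounded real-linear map $\mathcal E$, from $\mathbb C$ to the span of two fixed real test fields, with $\la\mathcal Ea,\Phi'\ra=a$. In the situation of (c), $w-\mathcal Ea$ takes values in the kernel, and solves the linear equation with a source of size $O(|a|+\|F\|)$. This proves \eqref{duhamel}.
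\end{proof}

\section{Main steps toward proving non-uniqueness}

Consider an $R$-environment as in Lemma \ref{environment}, and a Navier--Stokes solution $u$ in $\Omega'$ with viscosity $\mu\ge0$ and time variable $s$. Put $w=u-\bar U$, $\zeta=\curl w$ and $a=\la w,\Phi'\ra$. Then $\partial_sw=Lw+F$, where
\begin{equation}\label{F}
F=-\PP(\zeta w^\perp)+\mu\nabla^\perp\zeta+\mu\Delta\bar U,\qquad\|F\|\le C\|\zeta\|_{4/3}\|\zeta\|_4+\mu\|\nabla\zeta\|+C\mu .
\end{equation}
By (F3) and Lemma \ref{environment}(a),
\begin{equation}\label{aeq}
\frac{da}{ds}=\lambda'a+\int w\otimes w:\nabla\Phi'\,dx+\mu\la w,\Delta\Phi'\ra .
\end{equation}
The energy estimate is
\begin{equation}\label{energy}
\frac12\frac d{ds}\|w\|^2\le-\int w\otimes w:\nabla\bar U\,dx+C\mu\|w\|,
\end{equation}
with equality when $\mu=0$. The vorticity satisfies
\[
\partial_s\zeta+u\cdot\nabla\zeta-\mu\Delta\zeta=-w\cdot\nabla\bar\omega+\mu\Delta\bar\omega,
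\]
and vanishes on the boundary if $\mu>0$. Uniformly in the environment, $\nabla\bar\omega$ is bounded in $L^2\cap L^\infty$ and $\Delta\bar\omega$ is bounded in $L^1\cap L^\infty$. With \eqref{BS} this yields
\begin{subequations}
\begin{equation}\label{vort}
\frac d{ds}\|\zeta\|_{4/3}\le C(\|w\|+\mu),\qquad\frac d{ds}\|\zeta\|_4\le C(\|\zeta\|_{4/3}+\mu),
\end{equation}
\begin{equation}\label{enstrophy}
\frac12\frac d{ds}\|\zeta\|^2+\mu\|\nabla\zeta\|^2\le C(\|w\|+\mu)\|\zeta\| .
\end{equation}
\end{subequations}
For $\mu=0$ these relations hold for every weak solution with $N(w)$ locally bounded in time, since its vorticity is a renormalized solution of the transport equation \cite{DL}.

In the first step, a perturbation of size $\eta^2$, about which we know only a few norms, excites the unstable mode at order $\eta^4$. We show that this mode nevertheless prevails. The combination of a semigroup estimate for the velocity with transport estimates for the vorticity comes from \cite{BGS,Lin}.

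\begin{proposition}\label{growth}
There is $\delta>0$ with the following property. Consider a sequence of environments with $R\to\infty$, of numbers $\eta\to0$, and of solutions such that, for some fixed $M\ge1$,
\begin{equation}\label{hyp1}
\mu+\|w(0)\|\le M\eta^2,\qquad\|\zeta(0)\|_{4/3}\le M\eta^{3/2},\qquad\|\zeta(0)\|_4\le M\eta^{1/2}.
\end{equation}
Assume that
\begin{equation}\label{hyp2}
\eta^{-4}e^{-\lambda's}a(s)\to\alpha(s)\quad\hbox{for each }s\ge0,\qquad\lim_{s\to\infty}\alpha(s)=\alpha_\infty\in\mathbb C\setminus\{0\}.
\end{equation}
Then, for all but finitely many terms of the sequence, there is a time $0\le S\le5\log(1/\eta)$ such that
\[
|a(S)|=\delta,\qquad N(w(s))\le\tfrac12e^{\kappa(s-S)}\quad\hbox{for }0\le s\le S .
\]
\end{proposition}

\begin{proof}
In this proof $C$ depends only on $\Omega$ and $V$. Let
\[
A(s)=|\alpha_\infty|\eta^4e^{s\re\lambda'},\qquad E(s)=K\big(A(s)+M^2\eta^2e^{s/5}\big),
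\]
where $K\ge2$ will be chosen before $\delta$. Define $S_1$ by $A(S_1)=2\delta$, so that $S_1=(4+o(1))\log(1/\eta)$. On $[0,S_1]$ one has $\eta^2e^{s/5}\le\eta$, hence $E\le2K\delta+o(1)$. Also $\int_0^sE\le5E(s)$.

Suppose that $\|w\|\le E$ on $[0,s_*]$, with $s_*\le S_1$. By interpolation $\|\zeta(0)\|\le M\eta$. So \eqref{vort} and \eqref{enstrophy} give, on this interval,
\begin{equation}\label{zetabounds}
\|\zeta\|_{4/3}\le M\eta^{3/2}+CE,\qquad\|\zeta\|\le M\eta+CE,\qquad\|\zeta\|_4\le2M\eta^{1/2}+CE .
\end{equation}
Let $I\subset[0,s_*]$ be an interval of length at most $1$ with right endpoint $s$. By \eqref{enstrophy}, $\int_I\mu\|\nabla\zeta\|\le C\mu^{1/2}(M\eta+E(s))$. Therefore \eqref{F} gives
\begin{equation}\label{Fbound}
\int_I\|F\|\le CM^2\eta^2+(CK\delta+o(1))E(s).
\end{equation}

By \eqref{aeq}, the derivative of $e^{-\lambda's}a$ is bounded by $Ce^{-s\re\lambda'}E^2$. Thus, for $s_0\le s\le s_*$,
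\[
\eta^{-4}\big|e^{-\lambda's}a(s)-e^{-\lambda's_0}a(s_0)\big|\le CK^2\big(\delta|\alpha_\infty|+M^4e^{-s_0/2}\big).
\]
We require that $CK^2\delta\le\frac18$, and we fix $s_0$ large, depending on $K$, $M$ and $\alpha$. By \eqref{hyp2},
\begin{equation}\label{abounds}
\tfrac12A(s)\le|a(s)|\le2A(s)\qquad\hbox{for }s_0\le s\le s_* .
\end{equation}
For $s\le\min(s_0,s_*)$, the same bound on the derivative gives $a(s)=O(\eta^4)$. So $|a|\le2A+\eta^2$ on all of $[0,s_*]$.

Inserting this and \eqref{Fbound} in \eqref{duhamel}, and using $\gamma<\frac15$, we find that
\[
\|w\|\le\Big(\frac CK+CK\delta+o(1)\Big)E\qquad\hbox{on }[0,s_*].
\]
For $K$ large and then $\delta$ small, the right side is at most $E/2$. By continuity, all the preceding bounds hold with $s_*=S_1$. By \eqref{abounds} there is $S\le S_1$ with $|a(S)|=\delta$. For $s\le S$, \eqref{zetabounds} gives
\[
N(w(s))\le CK\delta\,e^{\kappa(s-S)}+O(\eta^{1/2}).
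\]
Since $e^{-\kappa S}\ge\eta^{1/4}$, the conclusion follows if $CK\delta\le\frac14$. None of the conditions on $K$ and $\delta$ involves $M$ or $\alpha$.
\end{proof}

Next we show that, up to symmetries, an isolated ring can break up in only one way. This is a statement about an unstable manifold (compare \cite{LZ}), but we need it for weak solutions.

\begin{proposition}\label{ancient}
There is a solution $U$ of the Euler equations on $\R^2\times\R$, whose vorticity is Lipschitz and compactly supported, uniformly on each half line $(-\infty,s_1]$, such that
\begin{equation}\label{expansion}
\|U(s)-V-2\re(e^{\lambda s}\Xi)\|=O(e^{2s})\qquad\hbox{as }s\to-\infty .
\end{equation}
Let $V+w$ be any weak solution on $\R^2\times\R$ for which $N(w(s))$ is locally bounded, and is $O(e^{\kappa s})$ as $s\to-\infty$. Then either $w=0$, or $V+w$ is obtained from $U$ by a rotation and a translation in time.
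\end{proposition}

\begin{proof}
Let $u=V+w$ be the smooth solution with $w(-n)=2\re(e^{-\lambda n}\Xi)$. As long as $\|w(s)\|\le3\|\Xi\|e^s$, we get $N(w)\le Ce^s$ from \eqref{vort}, and so $\|F\|\le Ce^{2s}$. Since $\|e^{tL_\infty}\|\le Ce^t$, this implies
\[
\|w(s)-2\re(e^{\lambda s}\Xi)\|\le Ce^{2s}.
\]
These bounds therefore hold on $[-n,s_0]$, with $s_0$ independent of $n$.

By \eqref{BS}, $\|w\|_\infty\le Ce^s$. Hence $\|\zeta\|_\infty\le Ce^s$ and, after decreasing $s_0$, the vorticity $\omega=g+\zeta$ stays supported in a fixed annulus away from the origin. As long as $|\nabla\omega|\le\|g'\|_\infty+1$, interpolation gives $\|\nabla w\|_\infty\le C\|\zeta\|_{C^{0,1/2}}\le Ce^{s/2}$. Differentiating the transport equation in polar coordinates, we then have
\[
(\partial_s+u\cdot\nabla)\partial_\theta\omega=O(e^{s/2}),\qquad(\partial_s+u\cdot\nabla)\partial_r\omega=-\varpi'\,\partial_\theta\omega+O(e^{s/2}).
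\]
It follows that $|\partial_\theta\omega|\le Ce^{s/2}$ and $|\partial_r\omega|\le\|g'\|_\infty+Ce^{s/2}$. So the bound on $\nabla\omega$ persists up to $s_0$, if $s_0$ is sufficiently negative. Letting $n\to\infty$ along a subsequence gives $U$ on $(-\infty,s_0]$. It extends to all times by the classical two-dimensional theory \cite{MB}. Note that $\|\curl(U-V)\|_\infty=O(e^s)$.

Now let $w$ be as in the second assertion, and write $w=2\re(a\Xi)+w^\flat$, with $a=\la w,\Phi\ra$. Suppose that $N(w)=O(e^{\beta s})$ as $s\to-\infty$, for some $\beta\ge\kappa$. Then $\|F\|=O(e^{2\beta s})$. Duhamel's formula from $-\infty$ and \eqref{dich0} give $\|w^\flat\|=O(e^{2\beta s})$. By \eqref{aeq}, $a=O(e^{2\beta s})$ if $2\beta<1$, while $a=a_0e^{\lambda s}+O(e^{2\beta s})$, for some $a_0\in\mathbb C$, if $2\beta>1$. By \eqref{vort}, we may then replace $\beta$ by $\min(2\beta,1)$. Starting from $\beta=\frac1{20}$, we obtain after finitely many steps
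\[
N(w)=O(e^s),\qquad\|w-2\re(a_0e^{\lambda s}\Xi)\|=O(e^{2s}).
\]

If $a_0\ne0$, let $V+W$ be the rotated and time-translated copy of $U$ with the same coefficient $a_0$. If $a_0=0$, let $W=0$. The difference $d=w-W$ is $O(e^{2s})$ in $L^2$. With $\xi=\curl d$, it satisfies
\[
\partial_s\xi+(V+w)\cdot\nabla\xi=-d\cdot\nabla\curl(V+W),\qquad\partial_sd=L_\infty d-\PP\big(\xi w^\perp+(\curl W)d^\perp\big).
\]
Let $m=\sup_{s\le s_1}e^{-2s}\|d(s)\|$, with $s_1\le0$. The first equation gives $\|\xi(s)\|\le Cme^{2s}$ for $s\le s_1$. Since $\|w\|_\infty+\|\curl W\|_\infty=O(e^s)$, the second one gives $m\le Ce^{s_1}m$. Thus $d=0$ for all sufficiently negative times. Since $V+W$ is Lipschitz, the energy estimate shows that $d=0$ for all times.
\end{proof}

By \eqref{nondeg}, a perturbation $v$ concentrated near the center of the ring enters \eqref{aeq} through
\begin{equation}\label{Q}
\int v\otimes v:\nabla\Phi(0)\,dx=2ic_0\,Q(v),\qquad\hbox{where}\quad Q(v)=\int_{\R^2}(v_1-iv_2)^2\,dx .
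\end{equation}
Rotating $v$ by an angle $\theta$ multiplies $Q(v)$ by $e^{-2i\theta}$. In particular $Q$ vanishes on circular flows.

We shall use two such perturbations. One is the solution $U$, which propagates the cascade. The other one starts the cascade. It is the pair of vortices
\[
Y=b\,\big(V(\cdot-3e_1)+V(\cdot+3e_1)\big),\qquad e_1=(1,0),
\]
which is stationary for the Euler equations, but whose two parts interact once viscosity has spread them. Let $\mathcal Y(s)$ be the Navier--Stokes solution in $\R^2$ with viscosity $\mu_*$ and initial value $Y$.

\begin{proposition}\label{laplace}
There are arbitrarily small $q>0$, and for each of them $b\in(0,q]$ and $\mu_*>0$, such that
\begin{equation}\label{nonzero}
\int_{-\infty}^\infty e^{-q\lambda s}Q(U(s))\,ds\ne0,\qquad\int_0^\infty e^{-q\lambda s}Q(\mathcal Y(s))\,ds\ne0 .
\end{equation}
\end{proposition}

\begin{proof}
The function $Q(U(s))$ is bounded, by conservation of energy. It is $O(e^s)$ at $-\infty$, by \eqref{expansion}. Its two-sided Laplace transform is thus holomorphic in the strip $0<\re z<1$.

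Let $f=U_1-iU_2$, so that $\curl U=2i\,\partial_{\bar z}f$ and $f=O(|x|^{-2})$ at infinity. Then
\[
\frac d{ds}\int\bar z^2\curl U\,dx=2\int\bar zf\curl U\,dx=2i\int\bar z\,\partial_{\bar z}(f^2)\,dx=-2i\,Q(U).
\]
On the other hand, by \eqref{expansion},
\[
\int\bar z^2\curl U\,dx=e^{\lambda s}\int\bar z^2\curl\Xi\,dx+O(e^{2s})\qquad\hbox{as }s\to-\infty,
\]
which is not constant, by \eqref{nondeg}. Hence $Q(U(s))$ does not vanish identically, and neither does its Laplace transform. The zeros of the latter are isolated, so the first condition in \eqref{nonzero} holds for all $q\in(0,1)$ outside a discrete set.

Let $V=\nabla^\perp\Psi$, with $\Psi$ radial and compactly supported, and let $Y_0=Y/b$. By Plancherel's theorem,
\[
Q(e^{t\Delta}Y_0)=c\int(\xi_1-i\xi_2)^2\cos^2(3\xi_1)\,|\widehat\Psi(\xi)|^2e^{-2t|\xi|^2}\,d\xi,\qquad c\ne0 .
\]
The angular mean of $(\xi_1-i\xi_2)^2\cos^2(3\xi_1)$ is $-\frac94|\xi|^4+O(|\xi|^6)$, and $\widehat\Psi$ is radial, analytic and not identically zero. So the bounded function $t\mapsto Q(e^{t\Delta}Y_0)$ is not identically zero. Choose $\mu_*$ such that its Laplace transform does not vanish at $q\lambda/\mu_*$. We have $\|\mathcal Y(s)/b\|\le\|Y_0\|$, and $\mathcal Y(s)/b\to e^{\mu_*s\Delta}Y_0$ in $L^2$ as $b\to0$. By dominated convergence, the second condition in \eqref{nonzero} holds for small $b$.
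\end{proof}

We fix $q,b,\mu_*$ satisfying \eqref{nonzero} and
\begin{equation}\label{qsmall}
q\le q_0,\qquad q\le\kappa/4,\qquad4q\|\nabla V\|_\infty\le\kappa/2 .
\end{equation}
From now on constants may depend on these numbers and on $h$. Set
\[
\sigma_j=q^{-j},\qquad\tau_j=\sum_{k\ge0}\frac{2^{-|j-k|}}{h(\sigma_k^{1/2})},\qquad P_j=\sigma_j\tau_j,\qquad\ell_j=e^{-P_{j-1}},\qquad\eta_j=\frac{\ell_j}{\ell_{j-1}} .
\]
By \eqref{osgood}, $\sum\tau_j<\infty$. Since $\tau_{j+1}\ge\tau_j/2$, we have $P_{j+1}\ge4P_j$. Thus
\begin{equation}\label{eta}
\eta_j\to0,\qquad\log(1/\eta_j)\le\sigma_{j-1}\tau_{j-1}.
\end{equation}
For a large integer $J$ and a set $\cN\subset\{J+1,J+2,\dots\}$, define
\begin{equation}\label{datum}
\bar u=\bar u^{\cN}=\sum_{j\ge J}\sigma_j\ell_j\,V\Big(\frac x{\ell_j}\Big)+\sum_{j\in\cN}\sigma_j\ell_j\,Y\Big(\frac x{\ell_j}-\eta_j^{-1/2}e_1\Big).
\end{equation}
The pair with index $j$ lies at distance $(\ell_j\ell_{j-1})^{1/2}$ from the origin, between the rings with indices $j$ and $j-1$. For large $J$ all the supports are disjoint and contained in $\Omega$. So $\bar u$ is a stationary solution, smooth away from the origin.

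Let us check \eqref{regularity}. If $P_i\le p<P_{i+1}$ and $i$ is large, then
\[
\|\nabla\bar u\|_p\le C\sum_j\sigma_je^{-2P_{j-1}/p}\le C\sigma_i=\frac{CP_i}{\tau_i}\le C\,p\,h(\sigma_i^{1/2})\le C\,p\,h(p).
\]
In the last step we used $P_i\ge2^{-i}\tau_0\sigma_i\ge\sigma_i^{1/2}$.

Denote by $\bar u_j$ the sum of the terms of \eqref{datum} with index at most $j$. The \emph{units of level $j$} are $\ell_j$ for length and $1/\sigma_j$ for time. In these units $\bar u_j=V+B$, where $(\Omega/\ell_j,B)$ is an $R$-environment and $R\to\infty$ as $j\to\infty$, uniformly in $J$ and $\cN$. The viscosity $\nu$ becomes $\mu_j=\nu/(\sigma_j\ell_j^2)$.

We write $N_j$ for the norm $N$ in these units, and $a_j(t)$ for the amplitude $\la u^\nu(t)-\bar u_j,\Phi'\ra$ computed in these units, $t$ being the original time. By (F3), $a_j(0)=0$. Passing from the units of level $j$ to those of level $j-1$ multiplies
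\begin{equation}\label{scaling}
\hbox{times by }q,\qquad\|w\|\hbox{ and the viscosity by }\eta_j^2/q,\qquad\|\curl w\|_p\hbox{ by }\eta_j^{2/p}/q .
\end{equation}
In particular,
\begin{equation}\label{tails}
N_j(\bar u-\bar u_{j-1})\le C,\qquad N_{j-1}(\bar u-\bar u_{j-1})\le C\eta_j^{1/2}.
\end{equation}

We say that level $j$ is \emph{active at time $t_j$} if
\begin{equation}\label{active}
|a_j(t_j)|=\delta,\qquad N_j(u^\nu(t)-\bar u)\le e^{\kappa\sigma_j(t-t_j)}\quad\hbox{for }0\le t\le t_j .
\end{equation}
The viscosities that will produce a cascade are
\[
\nu^{(n)}=\mu_*\sigma_n\ell_n^2,\qquad n\in\cN .
\]

Before the next two steps we rewrite \eqref{aeq} for level $j-1$ in the units of level $j$. Let $\eta=\eta_j$, and let $\lambda',\Phi'$ belong to level $j-1$. Let $v(s)$ be $u^\nu-\bar u_{j-1}$ in the units of level $j$. Then
\begin{equation}\label{seed}
\frac d{ds}\big(e^{-q\lambda's}a_{j-1}\big)=\frac{\eta^4}q\,e^{-q\lambda's}\,G[v(s)],
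\end{equation}
where
\[
G[v]=\int v\otimes v:(\nabla\Phi')(\eta x)\,dx+\mu_j\int v\cdot\eta(\Delta\Phi')(\eta x)\,dx .
\]
Since $\|\eta(\Delta\Phi')(\eta\,\cdot)\|=\|\Delta\Phi'\|\le C$, we have
\begin{equation}\label{Glip}
|G[v]-G[\tilde v]|\le C(\|v\|+\|\tilde v\|+\mu_j)\|v-\tilde v\| .
\end{equation}
The first integral in $G$ vanishes if $v$ is a stationary Euler flow. The second one vanishes if $v$ is supported away from $\bar u_{j-1}$. In particular $G[\bar u-\bar u_{j-1}]=0$.

\begin{proposition}\label{transfer}
If $J$ is large enough, the following holds for every $\cN$, all $J<j<n$, and $\nu=\nu^{(n)}$. If level $j$ is active at time $t_j$, then level $j-1$ is active at some time $t_{j-1}\le t_j+5\tau_{j-1}$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of counterexamples with $J\to\infty$, hence with $j\to\infty$. Along it $\eta=\eta_j\to0$ and $\mu_j\le\mu_*\eta_{j+1}^2/q\to0$. We use the units of level $j$, with $s=\sigma_j(t-t_j)$, and we put $w=u^\nu-\bar u_j$. For $t<0$ we extend $u^\nu$ by the Euler solution $\bar u$.

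\emph{Identification of the limit.} By \eqref{active} and \eqref{tails}, $N(w(s))\le e^{\kappa s}+o(1)$ for $s\le0$. By \eqref{energy} and \eqref{vort}, $N(w)$ is also bounded on bounded intervals of positive times. The vorticity equation gives weak equicontinuity of $\curl w$ in time. So, along a subsequence, $w$ converges in $L^2_{\rm loc}$, locally uniformly in $s$, to a field $W$ such that $V+W$ solves the Euler equations on $\R^2\times\R$.

The limit satisfies $N(W(s))\le e^{\kappa s}$ for $s\le0$. By Lemma \ref{environment}(b), $|\la W(0),\Phi\ra|=\delta$. Proposition \ref{ancient} shows that $V+W$ is a rotated and time-translated copy of $U$. These symmetries multiply the first integral in \eqref{nonzero} by a nonzero factor. Hence
\begin{equation}\label{nonzero2}
\int_{-\infty}^\infty e^{-q\lambda s}Q(V+W(s))\,ds\ne0 .
\end{equation}

\emph{No energy is lost at infinity.} Let $m(s)=\|w(s)\|^2-\|W(s)\|^2$. By the local convergence, the integral of $|w|^2$ over $\supp B$ is at most $m+o(1)$. By \eqref{qsmall}, $\|\nabla B\|_\infty\le\kappa/2$. Subtracting from \eqref{energy} the corresponding equality for $W$, we get $dm/ds\le\kappa m+o(1)$ on bounded intervals. Thus, for $s_0<\min(s,0)$,
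\[
\limsup m(s)\le e^{\kappa(s-s_0)}e^{2\kappa s_0}.
\]
Letting $s_0\to-\infty$, we conclude that $m(s)\to0$ for every $s$.

\emph{Excitation of the next ring.} The field $v$ in \eqref{seed} is $V+w+Y'$, where $Y'$ is either zero or $Y(\cdot-\eta^{-1/2}e_1)$. By the previous step, $w(s)$ tends to zero in $L^2(\supp Y')$. Since $Y'$ is stationary and $\mu_j\to0$, Lemma \ref{environment} and \eqref{Q} give
\[
G[v(s)]\to2ic_0\,Q(V+W(s))\qquad\hbox{for every }s .
\]
The convergence is locally bounded. For $s\le0$ we have $|G[v(s)]|\le Ce^{\kappa s}$, by \eqref{Glip} with $\tilde v=\bar u-\bar u_{j-1}$ and by \eqref{active}. Recall that $q\le\kappa/4$, and that $a_{j-1}=0$ for $t\le0$. Integrating \eqref{seed} and using dominated convergence, we obtain
\[
\eta^{-4}e^{-q\lambda's}a_{j-1}\longrightarrow\frac{2ic_0}q\int_{-\infty}^se^{-q\lambda r}Q(V+W(r))\,dr .
\]

\emph{Conclusion.} We now pass to the units of level $j-1$, keeping the origin of time at $t_j$. By the last formula and \eqref{nonzero2}, hypothesis \eqref{hyp2} holds. Hypothesis \eqref{hyp1} follows from \eqref{active}, \eqref{tails} and \eqref{scaling}. Let $S$ be given by Proposition \ref{growth}, and set $t_{j-1}=t_j+S/\sigma_{j-1}$. Then $|a_{j-1}(t_{j-1})|=\delta$, and $t_{j-1}\le t_j+5\tau_{j-1}$ by \eqref{eta}. Moreover,
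\[
N_{j-1}(u^\nu(t)-\bar u)\le
\begin{cases}
\frac12e^{\kappa\sigma_{j-1}(t-t_{j-1})}+C\eta^{1/2},&t_j\le t\le t_{j-1},\\[2pt]
C\eta^{1/2}e^{\kappa\sigma_j(t-t_j)},&0\le t\le t_j .
\end{cases}
\]
Since $e^{-\kappa S}\ge\eta^{1/4}$ and $\sigma_j\ge\sigma_{j-1}$, both expressions are at most $e^{\kappa\sigma_{j-1}(t-t_{j-1})}$ when $\eta$ is small. So level $j-1$ is active at time $t_{j-1}$, which is a contradiction.
\end{proof}

The next proposition shows that viscosity alone starts the cascade.

\begin{proposition}\label{ignition}
If $J$ is large enough, then for every $\cN$, every $n\in\cN$ and $\nu=\nu^{(n)}$, level $n-1$ is active at some time $t_{n-1}\le5\tau_{n-1}$.
\end{proposition}

\begin{proof}
We again consider a sequence of counterexamples with $J\to\infty$. Let $\eta=\eta_n$. We use the units of level $n$, in which the viscosity is $\mu_*$, and we write $Z$ for $\bar u_{n-1}$ in these units. The field $Z$ vanishes on a disc of radius $c/\eta$, and
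\[
\|\nabla Z\|_\infty+\|\Delta Z\|\le C,\qquad\|\nabla\Delta Z\|_\infty+\|\Delta^2Z\|\le C\eta^2 .
\]
The initial value is $Z+V+Y(\cdot-\eta^{-1/2}e_1)$, up to $o(1)$ in $L^2$.

Fix $T,\epsilon>0$. Both $e^{\mu_*s\Delta}V$ and $\mathcal Y(s)$ solve the Navier--Stokes equations in $\R^2$. We approximate them within $\epsilon$, in $C^1([0,T];H^3)$, by compactly supported divergence free fields $v^{(1)}$ and $v^{(2)}$. We also approximate their pressure gradients, in $C([0,T];L^2)$, by gradients of compactly supported functions. Set
\[
\tilde v(s)=\mu_*s\,\Delta Z+v^{(1)}(s)+v^{(2)}(s,\cdot-\eta^{-1/2}e_1).
\]
For small $\eta$ the three terms have disjoint supports. For each $s$, the field $Z+\mu_*s\Delta Z$ is a sum of vortices with disjoint supports, so its nonlinear term is a gradient. Hence $Z+\tilde v$ is uniformly Lipschitz, and solves the Navier--Stokes equations on $[0,T]$ up to a gradient and an error of size $C_T\epsilon+o(1)$ in $L^2$. The energy estimate for the difference gives
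\[
\|v(s)-\tilde v(s)\|\le C_T\epsilon+o(1)\qquad\hbox{for }0\le s\le T,
\]
where $v=u^\nu-Z$ is the field in \eqref{seed}.

We have $G[\mu_*s\Delta Z]=0$. Indeed, the first integral vanishes because $\Delta Z$ is stationary, and the second one vanishes by (F3) applied to $\Delta^2Z$. After multiplication by $\eta$, the supports of the other two terms of $\tilde v$ shrink to the origin. Thus $G[\tilde v]\to2ic_0\big(Q(v^{(1)})+Q(v^{(2)})\big)$. Now $Q(e^{\mu_*s\Delta}V)=0$, and $\epsilon$ is arbitrary. By \eqref{Glip} and \eqref{seed},
\[
\eta^{-4}e^{-q\lambda's}a_{n-1}\longrightarrow\frac{2ic_0}q\int_0^se^{-q\lambda r}Q(\mathcal Y(r))\,dr\qquad\hbox{for every }s\ge0 .
\]

By \eqref{nonzero}, hypothesis \eqref{hyp2} holds in the units of level $n-1$. Hypothesis \eqref{hyp1} holds at $t=0$, by \eqref{scaling} and \eqref{tails}. As at the end of the previous proof, Proposition \ref{growth} shows that level $n-1$ is active at a time $t_{n-1}\le5\tau_{n-1}$, which is a contradiction.
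\end{proof}

We fix $J$ such that Propositions \ref{transfer} and \ref{ignition} hold. The last step provides the viscosities for which no cascade occurs.

\begin{proposition}\label{quiet}
If $\cN$ is finite, then $u^\nu\to\bar u^{\cN}$ in $C([0,T];L^2)$ as $\nu\to0$, for every $T$.
\end{proposition}

\begin{proof}
Write $\bar u^{\cN}=\sum_{i=0}^kZ_i$, where $Z_0$ is the sum of all the concentric rings and $Z_1,\dots,Z_k$ are the remaining vortices. These are circular flows with disjoint compact supports. Choose cut-off functions $\chi_i\in C_c^\infty(\Omega)$ with disjoint supports, such that $\chi_i$ is radial about the center of $Z_i$ and equals $1$ near $\supp Z_i$.

Let $\tilde u=\sum_i\chi_i\,e^{\nu t\Delta}Z_i$, with the heat semigroup of $\R^2$. Each term is a circular flow, so $\tilde u$ is divergence free and $\tilde u\cdot\nabla\tilde u$ is a gradient. On $[0,T]$ the Gaussian bounds give $\|(\partial_t-\nu\Delta)\tilde u\|\le Ce^{-c/\nu}$. Since $\nabla Z_i\in L^4$, we also have $\|\nabla\tilde u\|_\infty\le C(\nu t)^{-1/4}$. The energy estimate yields
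\[
\|u^\nu(t)-\tilde u(t)\|\le C\exp\big(C\nu^{-1/4}-c/\nu\big),
\]
and $\tilde u\to\bar u^{\cN}$ in $C([0,T];L^2)$.
\end{proof}

We can now prove Theorem \ref{main}. We choose $\cN=\{n_1<n_2<\cdots\}$ inductively, starting from $n_1=J+1$. Given $\cN_k=\{n_1,\dots,n_k\}$, Proposition \ref{quiet} provides $\nu_k'<1/k$ such that the solution with viscosity $\nu_k'$ and initial value $\bar u^{\cN_k}$ stays within $1/k$ of that value in $L^2$, for $t\le k$. Whatever the later choices, $\|\bar u^{\cN}-\bar u^{\cN_k}\|\le C\sigma_{n_{k+1}}\ell_{n_{k+1}}^2$. By continuous dependence at the fixed viscosity $\nu_k'$, we can take $n_{k+1}$ so large that the solution with initial value $\bar u=\bar u^{\cN}$ satisfies
\begin{equation}\label{steadylimit}
\sup_{t\le k}\|u^{\nu_k'}(t)-\bar u\|\le3/k .
\end{equation}

For every $\nu$, the norms $\|u^\nu(t)\|$ and $\|\curl u^\nu(t)\|_p$ are nonincreasing in time. By \eqref{BS} and the vorticity equation, the family $(u^\nu)_{\nu\le1}$ is precompact for uniform convergence on compact subsets of $\overline\Omega\times[0,\infty)$. Every limit as $\nu\to0$ is a weak solution of \eqref{euler} with initial value $\bar u$, and belongs to $L^\infty((0,\infty);W^{1,p})$ for $2\le p<\infty$. Its time derivative lies in $L^\infty_tL^2_x$, so it conserves energy. It conserves the norms of the vorticity by \cite{DL}. By \eqref{steadylimit}, the limit along $\nu_k'$ is $\bar u$.

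Let $u$ be the limit along a subsequence $(\nu_k)$ of $(\nu^{(n)})_{n\in\cN}$, and fix $j\ge J$. If $n>j$ and $\nu=\nu^{(n)}$, Propositions \ref{ignition} and \ref{transfer} show that level $j$ is active at some time not exceeding
\[
T_j=5\sum_{i\ge j}\tau_i .
\]
By (F3), $a_j(t)$ is the pairing of $u^\nu(t)-\bar u$ with a square integrable field which does not depend on $\nu$. We may thus pass to the limit in the equality $|a_j(t_j)|=\delta$, and we find that $u(t)\ne\bar u$ for some $t\le T_j$. Since $T_j\to0$, the solution $u$ is not stationary on any interval $[0,T]$. This proves (i) and (ii).

For the last assertion, consider the solutions with viscosity $\nu^{(n)}$ and initial value $\bar u^{\{n\}}$. These initial values satisfy \eqref{regularity} uniformly, and they converge to the circular flow $\bar u^{\emptyset}$. For $j<n$, the field which defines $a_j$ does not depend on $n$. The same limiting argument gives (i) for $\bar u^{\emptyset}$.\qed

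\section{Remarks}

\begin{remark}
Condition \eqref{osgood} is necessary. Suppose that \eqref{regularity} holds, and let $u$ be a solution with initial value $\bar u$ and with the regularity stated in (i). Then $E=\|u-\bar u\|^2$ satisfies
\[
E'\le2\|\nabla\bar u\|_p\,\|u-\bar u\|_\infty^{2/p}E^{1-1/p}.
\]
For small $E$, the choice $p=\log(1/E)$ gives $E'\le CE\log(1/E)\,h(\log(1/E))$. If the integral in \eqref{osgood} diverges, Osgood's lemma yields $E=0$. This is Yudovich's argument \cite{Y95}; see also \cite{DIS}. Thus the bound $\|\nabla\bar u\|_p=O(p\log p)$ guarantees uniqueness, while $O(p(\log p)^{1+\epsilon})$ does not, for any $\epsilon>0$.

If assumptions are made on the vorticity only, a factor $p$ is lost in the Calder\'on--Zygmund inequality. In those terms a gap remains between \cite{Y95} and Theorem \ref{main}. For instance, we do not decide uniqueness for exponentially integrable vorticity.
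\end{remark}

\begin{remark}
Since $\bar u$ is stationary, delaying $u$ by an arbitrary time gives a continuum of distinct solutions with the same initial value. Planar flows on $\T^2$ may also be regarded as flows on $\T^3$, and $u^\nu$ is then the only Leray--Hopf solution, by weak--strong uniqueness. So, in three dimensions as well, energy conserving solutions in $L^\infty_tC^{0,\alpha}_x$ are not unique for any $\alpha<1$, and the inviscid limit from a fixed initial value need not exist.
\end{remark}

\begin{remark}
The quantity $Q$ in \eqref{Q} is the trace free part of the Reynolds stress which the small scales exert on the next larger one. The only information used about $U$ at large positive times is that its energy is bounded. Likewise, the remains of the rings that have already broken up are controlled only through their energy and the $L^p$ norms of their vorticity. This is where the dimension two is essential.
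\end{remark}

\begin{remark}
In a bounded domain, the boundary condition in \eqref{ns} is used to control the vorticity, so the failure of convergence in (ii) has nothing to do with boundary layers. We do not treat the no-slip condition. In particular, the theorem does not decide whether no-slip Navier--Stokes flows converge to a smooth Euler flow.
\end{remark}

\end{document}
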